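\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem*{Con}{Conjecture}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\fh{\mathfrak{h}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\bi{\mathbf{i}}
\def\bj{\mathbf{j}}
\def\a{\alpha}
\def\l{\lambda}
\def\ox{\otimes}
\def\vox{\mathbin{\overline{\otimes}}}
\def\bp{\boxplus}
\def\id{\mathrm{id}}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Classification of Representations of the Positive Quantum Group $G_q^+$ by Gauss-Lusztig Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

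\begin{abstract}
Let $G$ be a split real semisimple group of any Dynkin type, and let $q=e^{\pi ib^2}$ with $b^2\in(0,1)$ irrational. We prove that every unitary representation of the positive quantum Borel group $B_q^+$ is a direct sum, indexed by the Weyl group, of representations given by Lusztig's parametrization in terms of $q$-tori. We deduce the split real analogue of Soibelman's theorem: the irreducible representations of the $C^*$-algebra of the positive quantum group $G_q^+$ are in bijection with the symplectic leaves of the totally nonnegative semigroup $G_{\geq0}$. This $C^*$-algebra is of type I, and it has a composition series indexed by the double Bruhat cells in their closure order.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to find all representations of the algebra of continuous functions on the positive quantum group $G_q^+$, and all unitary representations of its Borel subgroup $B_q^+$. We show that each of them has a Gauss-Lusztig decomposition.

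Let $G$ be a split real semisimple group with simple roots $\a_i$ $(i\in I)$, Weyl group $W$, longest element $w_0$, and root subgroups $x_i,y_i$. Let $T$ be the positive part of the split torus. By Lusztig \cite{Lu1}, the totally nonnegative semigroup $G_{\geq0}$ is a disjoint union of cells $G_{>0}^{u,v}$ with $u,v\in W$. A cell consists of the products
\begin{equation}\label{cell}
y_{j_n}(c_n)\cdots y_{j_1}(c_1)\,h\,x_{i_1}(a_1)\cdots x_{i_m}(a_m),\qquad a_k,c_l>0,\ h\in T,
\end{equation}
where $(j_1,\dots,j_n)$ and $(i_1,\dots,i_m)$ are reduced words for $u^{-1}$ and $v$.

Ip \cite{Ip1} quantized the open cell for $GL_N$. He replaced the parameters in \eqref{cell} by positive operators which commute up to powers of $q$, and asked whether the result fits into the theory of locally compact quantum groups. Haar weights were constructed in type $A$ by De Commer, Schrader, Shapiro and Voigt \cite{DSSV}, and for the Borel subgroups of classical type by De Commer, Janssens and Malfait \cite{DJM}. These works start from one representation by $q$-tori, and they leave open which other representations there are.

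For a compact quantum group $K_q$ this question is answered by Soibelman's theorem \cite{So}: the irreducible representations of $C(K_q)$ correspond to the symplectic leaves of $K$. His proof uses bounded generators and eigenvectors, and neither is available when $|q|=1$.

The group $B_q^+$ is a von Neumann algebra $M$ with a coproduct $\Delta$. It is generated by a torus and by the quantized parameters $a_1,\dots,a_m$ of a reduced word $(i_1,\dots,i_m)$ for $w_0$. A \emph{unitary representation} on $H$ is a unitary $U\in B(H)\vox M$ with $(\id\ox\Delta)U=U_{12}U_{13}$. Below, $g_i$ is the quantum exponential function, $\bp$ is the form sum, and $q$-commutation relations are meant in the integrated sense.

\begin{Thm}[Gauss-Lusztig decomposition of representations]\label{intro1}
Every unitary representation of $B_q^+$ has the form
$$U=g_{i_1}(e_{i_1}\ox a_1)\cdots g_{i_m}(e_{i_m}\ox a_m)\,\cG$$
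for unique positive operators $e_i$ and unique torus operators $K_\l$ on $H$, where $\cG$ is the Gaussian built from the two tori. Moreover:
\begin{itemize}
\item[(1)] There is a unique decomposition $H=\bigoplus_{w\in W}H_w$, and for each reduced word $(j_1,\dots,j_n)$ of $w$ there are unique strictly positive operators $c_1,\dots,c_n$ on $H_w$, such that
$$e_i=\mathop{\bp}_{j_k=i}c_k,\qquad c_kc_l=q^{(\a_{j_k},\a_{j_l})}c_lc_k\ \ (k<l),\qquad c_kK_\l=q^{(\a_{j_k},\l)}K_\l c_k .$$
\item[(2)] All operators of this form define unitary representations.
\end{itemize}
\end{Thm}

We will see that $B_q^+$ is self-dual, so the theorem also describes the representations of $C_0(B_q^+)$. The $C^*$-algebra $C_0(G_q^+)$ is obtained by joining two copies of $C_0(B_q^+)$ along their torus, as in the Gauss decomposition (Definition \ref{defG}).

\begin{Thm}\label{intro2}
\begin{itemize}
\item[(1)] The irreducible representations of $C_0(G_q^+)$ are in bijection with the symplectic leaves of $G_{\geq0}$. Those attached to $G_{>0}^{u,v}$ form a locally closed subset $\Sigma_{u,v}$ of the spectrum, homeomorphic to $\ker(u-v)^*$.
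\item[(2)] The closure of $\Sigma_{u,v}$ is the union of the $\Sigma_{u',v'}$ with $u'\leq u$ and $v'\leq v$ in the Bruhat order.
\item[(3)] $C_0(G_q^+)$ is of type I. It has a finite composition series with subquotients $C_0(\Sigma_{u,v})\ox\cK$, where $\cK$ is an algebra of compact operators.
\end{itemize}
\end{Thm}

The proof of Theorem \ref{intro1} has three steps. First, the operators $c_k$ are determined by their sums; we transfer this from algebra by pairing two different dense domains against each other. Second, the tensor product of any representation with the representation of the open cell again belongs to the open cell; this comes from a scaling limit of a sequence of mutations. Third, the letters of $w_0$ can be removed from this tensor product one at a time.

Several ingredients come from earlier work. The rank one case of Theorem \ref{intro1} is a form of Woronowicz's characterization of the quantum exponential function \cite{Wo}. The map sending $e_i$ to a sum of $q$-commuting variables is Feigin's homomorphism, and Lemma \ref{rect} and the algebraic half of Proposition \ref{unique} follow Berenstein \cite{Be}. Braid moves were factored into mutations by Fock and Goncharov \cite{FG}, and used for the Borel subgroup in \cite{Ip2,DJM}, where the identity \eqref{abs} also has its origin. For the open cell, the variables $c_k$ were recovered from their sums in type $A$ in \cite{DSSV} and in classical types in \cite{DJM}; see also \cite{IT}. Lemma \ref{twist} is an operator version of the twist map of \cite{BFZ} and of the symmetry of potentials in \cite{GS}. Theorem \ref{intro2} parallels the results on $C(K_q)$ in \cite{So,NT} and on primitive ideals in \cite{Jo}. The unitary dual of $G_q^+$ itself, discussed in rank one in \cite{Ma}, is a different problem and is not treated here.

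In Section \ref{sec:tori} we collect the analytic tools. Section \ref{sec:lus} studies sums of quantized Lusztig parameters. In Section \ref{sec:borel} we define $B_q^+$ and extract generators from a unitary representation. Theorem \ref{intro1} is proved in Section \ref{sec:main}, and Theorem \ref{intro2} in Section \ref{sec:cstar}.

\section{$q$-tori and the quantum exponential function}\label{sec:tori}

As in \cite{Ip1}, we take $0<b<1$ with $b^2$ irrational, and we write $q^s=e^{\pi ib^2s}$. Hilbert spaces are separable. A \emph{positive} operator is self-adjoint with spectrum in $[0,\infty)$, and it is \emph{strictly positive} if it is also injective. Positive operators converge in the strong resolvent sense. To \emph{amplify} is to tensor with the identity of $\ell^2$.

For positive $A,B$ we write $\<A,B\>=r$ if
$$A^{is}B^{it}=q^{-rst}B^{it}A^{is}\qquad(s,t\in\R),$$
where imaginary powers vanish on the kernel. This is the integrated form of $AB=q^rBA$. If $B$ is strictly positive, it says that $B^{it}AB^{-it}=e^{\pi b^2rt}A$.

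A \emph{Weyl family} is a tuple $X=(X_1,\dots,X_n)$ of strictly positive operators whose brackets are all defined. It amounts to a projective unitary representation $\pi$ of $\R^n$. The \emph{monomial} $[X^\nu]$, for $\nu\in\R^n$, is the strictly positive operator with imaginary powers $\pi(t\nu)$. The bracket is bilinear on monomials. We use the notation $[AB]$ also when $A$ or $B$ has a kernel, and then $[AB]$ vanishes on both kernels.

By the Stone-von Neumann theorem, a factorial Weyl family is a multiple of an irreducible one, and the latter is determined by the values of the central monomials. We call a Weyl family \emph{regular} if the joint spectral measure of the central monomials is equivalent to Lebesgue measure. Regular families with the same brackets are unitarily equivalent after amplification. Linearly independent monomials in a regular family form a regular family. A direct integral of rescalings $(s_jX_j)$ of a regular family is regular.

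Let $\cD(X)$ be the span of the vectors $\int e^{-\tau|s|^2+\zeta\cdot s}\pi(s)\xi\,ds$ with $\tau>0$ and $\zeta\in\C^n$. Every monomial maps $\cD(X)$ onto itself. Letting $\tau\to\infty$ shows that $\cD(X)$ is dense in the intersection of the domains of any finite set of monomials, for the joint graph norm. On $\cD(X)$, a form sum of monomials acts as the algebraic sum.

For $0<d\leq2$, let $g=g_{(d)}$ be the quantum exponential function $g_{b'}$ of \cite{BT} with $b'^2=b^2d/2$. It is a continuous function from $[0,\infty)$ to the unit circle with $g(0)=1$. We use the following known facts \cite{Wo,BT,DSSV}; see also \cite[Theorem 3.10]{IT}. If $\<A,B\>=d$, then $A+B$ is self-adjoint on the intersection of the domains, it equals $A\bp B$, and
\begin{gather}
g(A\bp B)=g(A)g(B),\label{G1}\\
g(B)Ag(B)^*=A\bp[AB],\qquad g(A)^*Bg(A)=B\bp[AB].\label{G2}
\end{gather}
Moreover, for a constant $\zeta$ of modulus one,
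\begin{equation}\label{G3}
g(s)g(s^{-1})=\zeta\exp\Big(\frac{i\log^2s}{2\pi b^2d}\Big)\qquad(s>0).
\end{equation}

In type $G_2$ we need one more formula. Let $d=2/3$ and $\kappa=2\cos(\pi b^2/3)>0$. For a Weyl pair with $\<A,B\>=2d$,
\begin{equation}\label{G4}
g(B)Ag(B)^*=A\bp\kappa[AB]\bp[AB^2],\qquad g(A)^*Bg(A)=B\bp\kappa[AB]\bp[A^2B].
\end{equation}
Indeed, by \eqref{G2} the first left side is the square of $A^{1/2}+[A^{1/2}B]$. Expanding the square shows that the two sides have the same quadratic form on $\cD(A,B)$, which is a form core for both. The second formula is proved in the same way.

\begin{Lem}\label{limit}
\begin{itemize}
\item[(1)] A positive operator $A$ is determined by the unitaries $g(sA)$, $s>0$, and they generate the same von Neumann algebra as $A$.
\item[(2)] Let $A_n$ be positive, and suppose that $g(sA_n)$ converges strongly to a unitary $\phi(s)$ for every $s>0$. Then $A_n$ converges to a positive operator $A$, and $\phi(s)=g(sA)$.
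\end{itemize}
\end{Lem}
\begin{proof}
For $h\in C_c(\R_{>0})$ put $\hat h(r)=\int h(s)g(sr)\,ds/s$. By \eqref{G3} and the Riemann-Lebesgue lemma, $\hat h\in C_0[0,\infty)$. These functions have no common zero. They separate points, because $g$ is nonconstant and continuous at $0$. So they generate the $C^*$-algebra $C_0[0,\infty)$, which gives (1).

In (2), the operators $\hat h(A_n)$ and their adjoints converge strongly. Hence $f(A_n)$ converges for all $f\in C_0[0,\infty)$, and the limit is a representation. It is nondegenerate because the $\phi(s)$ are unitary, so it has the form $f\mapsto f(A)$. Then $g(sA_n)\to g(sA)$.
\end{proof}

\begin{Lem}\label{expo}
Let $p_1,p_2$ be a Weyl pair with $\<p_1,p_2\>=d$, and let $\phi:\R_{>0}\to B(H)$ be bounded and measurable.
\begin{itemize}
\item[(1)] If $\phi(p_1\bp p_2)=\phi(p_1)$, then $\phi$ is almost everywhere constant.
\item[(2)] If $\phi$ is strongly continuous with unitary values and $\phi(p_1\bp p_2)=\phi(p_1)\phi(p_2)$, then $\phi(s)=g(se)$ for a positive operator $e$ on $H$.
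\end{itemize}
\end{Lem}
\begin{proof}
By the Stone-von Neumann theorem, the hypotheses also hold for the pairs $(p_1,sp_2)$. Put $z=[p_2p_1^{-1}]$, so that $p_1\bp sp_2=g(sz)p_1g(sz)^*$.

In (1), $\phi(p_1)$ commutes with all $g(sz)$. It therefore commutes with the unitaries $z^{it}$, which dilate $p_1$.

In (2), put $A=\phi(p_1)^*z\phi(p_1)$. The hypothesis reads $g(sA)=\phi(sp_2)g(sz)$. Conjugating by a suitable $p_2^{it}$ gives $g(sA_\epsilon)=\phi(sp_2)g(s\epsilon z)$ with $A_\epsilon$ positive. Let $\epsilon\to0$. By Lemma \ref{limit}, $\phi(sp_2)=g(sA_0)$ for a positive $A_0$, and $A_0$ commutes with $p_2$. Decomposing over the spectrum of $p_2$, we get $\phi(sr)=g(sA_0(r))$ for almost every $r$ and all $s$. Fix such an $r$ and take $e=A_0(r)/r$.
\end{proof}

The \emph{mutation} of a Weyl family $X$ at a monomial $z$ is the family $g(z)^*Xg(z)$. Its \emph{classical counterpart} is the map
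\begin{equation}\label{class}
X_j\mapsto X_j(1+z)^{-\<X_j,z\>/d}
\end{equation}
on $\R_{>0}^n$. In a sequence of mutations, each monomial is evaluated on the current family. Thus mutating first at $z_1$ and then at $z_2$ amounts to conjugation by $(g(z_2)g(z_1))^*$, written in the original variables.

\begin{Lem}\label{trop}
Let $X$ be regular, and let $X'(t)$ be the result of applying a fixed finite sequence of mutations to $(t^{\nu_j}X_j)$. Let $\nu'_j$ be the growth exponents, as $t\to\infty$, of the classical counterpart. Then $(t^{-\nu'_j}X'_j(t))$ converges to a regular Weyl family with the same brackets as $X$.
\end{Lem}
\begin{proof}
It suffices to treat one mutation, applied to $(t^{\nu_j}X_j(t))$ with $X(t)$ converging to a regular family. Then $z=t^\gamma z(t)$, where $z(t)$ converges to a strictly positive operator.

If $\gamma\leq0$, then $\nu'=\nu$ and $g(z)$ converges strongly to a unitary. If $\gamma>0$, then \eqref{G3} shows that the mutation sends a monomial $N$ to
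$$g(z^{-1})\,[Nz^{-\<N,z\>/d}]\,g(z^{-1})^*.$$
Here $g(z^{-1})\to1$, and the monomial substitution changes $\nu$ exactly as \eqref{class} does. In both cases the limit is obtained from the previous limit by a unitary conjugation or by an invertible, bracket-preserving monomial substitution.
\end{proof}

\section{Quantized Lusztig parameters}\label{sec:lus}

Let $\fh$ be the Euclidean space spanned by the roots, normalized so that long roots have $(\a,\a)=2$. Put $d_i=(\a_i,\a_i)$ and $g_i=g_{(d_i)}$. We write $\star$ for the Demazure product on $W$, determined by $w\star s_i=\max(w,ws_i)$.

\begin{Def}
A \emph{Feigin family} for a word $\bj=(j_1,\dots,j_n)$ is a Weyl family $c=(c_1,\dots,c_n)$ with $\<c_k,c_l\>=(\a_{j_k},\a_{j_l})$ for $k<l$. We give $c_k$ the \emph{weight} $\a_{j_k}$. The \emph{sums} of $c$ are the operators $e_i=\bp_{j_k=i}\,c_k$.

A family $e=(e_i)_{i\in I}$ of positive operators has \emph{type} $w$ if it consists of the sums of a Feigin family for a reduced word of $w$. The members of that Feigin family are called \emph{coordinates} of $e$. We call $e$ \emph{Lusztig} if it is a direct sum, over $H=\bigoplus_{w\in W}H_w$, of families of type $w$.
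\end{Def}

\begin{Lem}\label{moves}
Let $c$ be a Feigin family for $\bj$. Let $\bj'$ be obtained from $\bj$ by a braid move, or by replacing $ii$ with $i$. Then there is a Feigin family $\Theta\tilde c\,\Theta^*$ for $\bj'$ with the same sums as $c$. Here $\tilde c$ consists of linearly independent monomials in $c$ of the appropriate weights, and $\Theta$ is a product of factors $g_i(z)^{\pm1}$ with $z$ a monomial of weight zero in the affected variables. For the move $ii\to i$, we may take $\tilde c$ to be $c$ with either of the two variables omitted.

Consequently the sums of $c$ have type $s_{j_1}\star\cdots\star s_{j_n}$, and a family of type $w$ has coordinates for every reduced word of $w$.
\end{Lem}
\begin{proof}
A monomial of weight zero in the affected variables commutes with all other variables. So we may assume that $\bj$ is the affected subword. In this proof, products denote monomials and $+$ denotes $\bp$.

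The move $ii\to i$ follows from \eqref{G2} with $z=(c_2/c_1)^{\pm1}$. The move $ij\to ji$ for orthogonal roots is trivial. For the other moves we conjugate the sums by operators $g(z)^*$. By \eqref{G2} and \eqref{G4}, such a conjugation acts on a monomial $N$ as follows:
$$\begin{array}{ll}
\<N,z\>=0:& N\mapsto N,\\
\<N,z\>=\pm d:& N+Nz\mapsto N,\quad\text{respectively}\quad N\mapsto N+Nz,\\
\<N,z\>=\pm2d,\ d=\frac23:& N+\kappa Nz+Nz^2\mapsto N,\quad\text{respectively}\quad N\mapsto N+\kappa Nz+Nz^2.
\end{array}$$
In each case we reach the sums of $\tilde c=(c_0,c_1,\dots,c_{n-1})$, for a monomial $c_0$ whose brackets are the required ones. The substitution $c\mapsto\tilde c$ is invertible, so this also gives the reverse move.

\emph{Type $A_2$}, word $(i,j,i)$. Take $z=c_3/c_1$. Then $c_1+c_3\mapsto c_1$ and $c_2\mapsto c_0+c_2$, where $c_0=c_2c_3/c_1$.

\emph{Type $B_2$}, word $(l,s,l,s)$ with $l$ long and $s$ short. Put $X=c_3/c_1$. Conjugation by $g_l(X)^*$ turns the sums into $c_1$ and $c_2+c_2X+c_4$. Conjugation by $g_s(c_4/c_2)^*$ then replaces $c_4$ by $c_0=Xc_4$. Since $c_0$ commutes with $X$, undoing the first step gives $c_1+c_3$ and $c_0+c_2$.

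\emph{Type $G_2$}, word $(l,s,l,s,l,s)$. Put $X=c_3/c_1$, $Y=c_4/c_2$ and $Z=c_5/c_3$. These commute with $c_6$. In units of $1/3$ we have $d_l=6$, $d_s=2$, and
\begin{gather*}
\<c_1,X\>=6,\quad\<c_1,Y\>=\<c_1,Z\>=0,\qquad\<c_2,X\>=-6,\quad\<c_2,Y\>=2,\quad\<c_2,Z\>=0,\\
\<X,Y\>=-6,\quad\<X,Z\>=6,\quad\<Y,Z\>=-6.
\end{gather*}
Five successive conjugations give the following sums.
$$\begin{array}{l|l|l}
\text{factor}&e_l&e_s\\\hline
&c_1(1+X+XZ)&c_2(1+Y)+c_6\\
g_l(Z)^*&c_1(1+X)&c_2(1+Y+YZ)+c_6\\
g_l(X)^*&c_1&c_2(1+X+Y+YZ+XYZ)+c_6\\
g_s(YZ)^*&c_1&c_2(1+X+Y+\kappa Y^2Z+Y^3Z^2)+c_6\\
g_l(Y^3Z^2)^*&c_1&c_2(1+X+Y+\kappa Y^2Z+Y^4Z^2)+c_6\\
g_s(Y^2Z)^*&c_1&c_2(1+X+Y+XY^2Z+Y^3Z)+c_6
\end{array}$$
The monomial $z=c_6/c_4$ commutes with $c_1,c_2,X$, and $\<Y,z\>=2$, $\<Z,z\>=-6$. So conjugation by $g_s(z)^*$ absorbs $c_6$ into $c_2Y=c_4$, and produces from $c_2XY^2Z$ the new term $c_0=XYZc_6$. This term commutes with $X,Y,Z$. Undoing the five steps gives $c_1+c_3+c_5$ and $c_0+c_2+c_4$.

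The last assertion follows from the Matsumoto-Tits theorem.
\end{proof}

For a family $e$ of positive operators and a Feigin family $a$ for a word $(i_1,\dots,i_m)$, put
$$V(e;a)=g_{i_1}(e_{i_1}\ox a_1)\cdots g_{i_m}(e_{i_m}\ox a_m).$$

\begin{Lem}\label{rect}
Suppose that $e$ consists of the sums of a Feigin family $c$ for $\bj$, and let $E$ be the sums of $a$. Then
$$V(e;a)=g_{j_1}(c_1\ox E_{j_1})\cdots g_{j_n}(c_n\ox E_{j_n}).$$
In particular, if $e$ is Lusztig, then $V(e;a)$ depends only on the sums of $a$.
\end{Lem}
\begin{proof}
By \eqref{G1}, each side is the product of the factors $g_{i_k}(c_l\ox a_k)$ over all pairs with $j_l=i_k$, in one of the two lexicographic orders. These orders disagree only on pairs with $k<k'$ and $l>l'$. For such pairs the brackets of the $c$'s and of the $a$'s cancel, so the factors commute.
\end{proof}

\begin{Prop}\label{unique}
For a Lusztig family $e$, the subspaces $H_w$ are unique, and so are the coordinates for each reduced word.
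\end{Prop}
\begin{proof}
\emph{Step 1: algebra.} Let $\cF$ be the free algebra on generators $\theta_i$, with the twisted coproduct and bilinear form of \cite[1.2]{Lu2}, specialized at $v^{i\cdot j}=q^{-(\a_i,\a_j)}$. Let $\Phi_\bj$ be the homomorphism from $\cF$ to the abstract quantum torus of $\bj$ with $\theta_i\mapsto\sum_{j_k=i}c_k$. It is the iterated coproduct followed by the projection of the $k$-th factor onto $\C[\theta_{j_k}]$. Hence the coefficient of $c_1^{r_1}\cdots c_n^{r_n}$ in $\Phi_\bj(D)$ is a nonzero multiple of $(D,\theta_{j_1}^{r_1}\cdots\theta_{j_n}^{r_n})$.

Since $q$ is not a root of unity, the radical of the form is the Serre ideal \cite[8.30]{Ja}. So every homogeneous functional on $\cF$ that kills the Serre ideal has the form $(D,\cdot)$.

Let $\rho$ be the half sum of the positive roots, and consider the simple $U_q(\mathfrak g)$-module of highest weight $\rho$, with extremal vectors $\xi_{y\rho}$ for $y\in W$. Write $F_i$ for the lowering operators. If $s_iy<y$, then $U^+\xi_{y\rho}$ contains $\xi_{s_iy\rho}$ and is stable under $F_i$. By induction, for a reduced word $\bj$ of $w$,
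\begin{equation}\label{dem}
F_{j_n}^{r_n}\cdots F_{j_1}^{r_1}\xi_\rho\in U^+\xi_{w^{-1}\rho}.
\end{equation}
All weights of the right side are $\geq w^{-1}\rho$ in the dominance order.

The vector \eqref{dem} is nonzero of weight $w^{-1}\rho$ for exactly one tuple $r$, namely $r_k=(s_{j_{k-1}}\cdots s_{j_1}\rho,\a_{j_k}^\vee)\geq1$. Indeed, a smaller $r_n$ is excluded by \eqref{dem} for the word $(j_1,\dots,j_{n-1})$. A larger $r_n$ is excluded by the length of the $\a_{j_n}$-string through $w^{-1}\rho$. Now use induction on $n$.

Let $\phi(\theta_{k_1}\cdots\theta_{k_s})$ be the coefficient of $\xi_{w^{-1}\rho}$ in $F_{k_s}\cdots F_{k_1}\xi_\rho$. Choose $D,D'\in\cF$ with $(D,\cdot)=\phi$ and $(D',\cdot)=\phi(\theta_{j_1}\,\cdot)$. After rescaling $D$ and $D'$, we get
\begin{equation}\label{mono}
\Phi_\bj(D)=[c^r],\qquad\Phi_\bj(D')=[c^rc_1^{-1}].
\end{equation}
Also, if $\bj'$ is a reduced word for $w'$, then $\Phi_{\bj'}(D)=0$ unless $w^{-1}\rho\geq w'^{-1}\rho$.

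\emph{Step 2: analysis.} Let $c$ and $c'$ be coordinates for $\bj$ and $\bj'$ on summands $H_w$ and $H'_{w'}$ of two decompositions. The spaces $\cD(c)$ and $\cD(c')$ may be unrelated, but both are invariant domains for the same self-adjoint operators $e_i$. Moving these operators across the inner product one at a time gives
\begin{equation}\label{pair}
(\eta\,|\,\Phi_\bj(D)\xi)=(\Phi_{\bj'}(D)^\dagger\eta\,|\,\xi),\qquad\xi\in\cD(c),\ \eta\in\cD(c'),
\end{equation}
for every $D\in\cF$, where $\dagger$ is the formal adjoint.

Suppose $w\neq w'$. By symmetry we may assume that $w^{-1}\rho\not\geq w'^{-1}\rho$. Then \eqref{mono} and \eqref{pair} show that $\cD(c')$ is orthogonal to $[c^r]\cD(c)=\cD(c)$. Hence $H_w\perp H'_{w'}$, and the decomposition is unique.

Now let $\bj=\bj'$. Monomials are essentially self-adjoint on $\cD(c)$ and $\cD(c')$. So \eqref{mono} and \eqref{pair} give $[c^r]=[c'^r]$ and $[c^rc_1^{-1}]=[c'^rc_1'^{-1}]$, and therefore $c_1=c_1'$. By \eqref{G1} and Lemma \ref{limit}(1), we can cancel $c_1$ from $e_{j_1}$. The remaining coordinates then have equal sums, and we conclude by induction.
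\end{proof}

We will use two consequences without further comment. If a unitary multiplies each $e_i$ by a positive scalar, then it preserves every $H_w$ and multiplies the coordinates by the corresponding scalars. In particular, the projections onto the $H_w$ and the coordinates are affiliated with the von Neumann algebra $W^*(e)$ generated by $e$. It follows that $e$ is Lusztig if and only if its amplification is.

\section{Definition of $B_q^+$ and its generators}\label{sec:borel}

\begin{Def}
A \emph{system} $S=(K,e)$ consists of commuting strictly positive operators $K_\l$ $(\l\in\fh)$, with $\log K_\l$ linear in $\l$, and positive operators $e_i$ with $\<e_i,K_\l\>=(\a_i,\l)$. We write $K_i=K_{\a_i}$, and we call $S$ Lusztig if $e$ is. The \emph{product} of two systems is
$$S*S'=(K_\l\ox K'_\l,\ \ e_i\ox1\bp K_i\ox e_i').$$
\end{Def}

The product is associative. If $S$ and $S'$ have types $w$ and $w'$, then $S*S'$ is given by the concatenated Feigin family $(c_k\ox1,\,K_{j'_l}\ox c'_l)$, so it has type $w\star w'$.

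There are two kinds of elementary systems. For $t\in T$, let $\chi_t$ be the one-dimensional system with $K_\l=t^\l$ and $e=0$. For $i\in I$, let $\pi_i$ be the system on $L^2(\R)$ with
$$e_i=\mathsf p,\qquad e_j=0\ \ (j\neq i),\qquad K_\l=\mathsf k^{(\a_i,\l)},$$
where $(\mathsf p,\mathsf k)$ is the irreducible Weyl pair with $\<\mathsf p,\mathsf k\>=1$.

Call a system \emph{regular} if it has type $w_0$ and its coordinates, together with the $K_i$, form a regular Weyl family. By Lemma \ref{moves} this does not depend on the reduced word. For every reduced word $\bi=(i_1,\dots,i_m)$ of $w_0$, the system $F_\bi=\pi_{i_1}*\cdots*\pi_{i_m}$ is regular, since its coordinates and the $K_i$ are linearly independent monomials in $m$ Weyl pairs. Fix one such word, and write $F=F_\bi=(K^F,E)$. Let $a$ be its coordinates, and let $a^\bj$ be its coordinates for another reduced word $\bj$ of $w_0$.

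\begin{Lem}\label{reg}
If $S$ is Lusztig, then $F*S$ and $S*F$ are regular.
\end{Lem}
\begin{proof}
We may assume that $S=(K,e)$ has coordinates $c$ for a word $\bj$. Use coordinates of $F$ for a word ending in $j_1$. By Lemma \ref{moves}, a unitary conjugation which fixes the torus removes the variable $K^F_{j_1}\ox c_1$ from $F*S$. Repeating this, we find that $F*S$ is equivalent to $(K^F\ox K,E\ox1)$. This is a direct integral of rescalings of $F$, so it is regular. The argument for $S*F$ is the same.
\end{proof}

Let $M=W^*(K^F,E)=W^*(K^F,a)$. Every regular system $S$ determines a faithful normal representation $\iota_S$ of $M$ that sends $F$ to $S$.

\begin{Def}
The positive quantum Borel group $B_q^+$ is $M$ with the coproduct $\Delta=\iota_{F*F}$. Thus
$$\Delta(K^F_\l)=K^F_\l\ox K^F_\l,\qquad\Delta(E_i)=E_i\ox1\bp K^F_i\ox E_i.$$
\end{Def}

This is the definition used in \cite{DJM}. In type $A$, the variables $a_k$ are those of \cite{Ip1}, up to the diagonal twist in the normalization of $GL_q(N)$ used there.

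For two systems with tori $K$ and $K'$, regard $\log K$ and $\log K'$ as $\fh$-valued operators and put $\cG=\exp\big(\frac{i}{\pi b^2}(\log K,\log K')\big)$. If $X$ and $X'$ have weight $\beta$, meaning that $\<X,K_\l\>=\<X',K'_\l\>=(\beta,\l)$, then
\begin{equation}\label{gauss}
\cG(X\ox1)\cG^*=X\ox K'_\beta,\qquad\cG(1\ox X')\cG^*=K_\beta\ox X'.
\end{equation}
To a system $S=(K,e)$ on $H$ we attach the unitary
$$U_S=V(e;a)\,\cG\in B(H)\vox M.$$
We call $S$ \emph{consistent} if $V(e;a^\bj)$ is the same for all reduced words $\bj$ of $w_0$.

The unitary $U_S$ determines $S$, and its slices $(\id\ox\omega)U_S$ generate $W^*(K,e)$. Indeed, the rescalings of the regular family $(K^F,a)$ are automorphisms of $M$. Rescaling $K^F$ recovers $K$. Rescaling all but one of the $a_k$ towards $0$ then recovers $g_i(e_i\ox a_k)$. In particular, representations and systems have the same intertwiners.

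\begin{Prop}\label{gen}
Every unitary representation $U$ of $B_q^+$ equals $U_S$ for a consistent system $S$.
\end{Prop}
\begin{proof}
For regular $S$, put $U(S)=(\id\ox\iota_S)U$. For regular $S$ and $S'$, the representation property says that
\begin{equation}\label{mult}
U(S*S')=U(S)\,U(S'),
\end{equation}
with the evident placement of legs.

Now let $S$ be any Lusztig system. Using Lemma \ref{reg} to compute $U(F*S*F)$ in two ways, we get
$$U(F)^*\,U(F*S)=U(S*F)\,U(F)^*.$$
The left side is trivial on the last copy of $F$, and the right side is trivial on the first copy. So both sides equal a unitary $U(S)$ on $H\ox H_S$. This extension is compatible with amplification and with unitary equivalence. It satisfies \eqref{mult}, as we see by expanding $U(S*S'*F)$.

The operators $u(t)=U(\chi_t)$ form a unitary representation of $T$. It is strongly continuous, because the rescaling action on $M$ is. Write $u(t)=\exp\big(\frac{i}{\pi b^2}(\log K,\log t)\big)$. This defines $K$.

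Conjugation by $\mathsf p^{is}$ turns $\pi_i$ into $\pi_i*\chi_t$, where $\log t=-\pi b^2s\,\a_i$. So it multiplies both $U(\pi_i)$ and $\cG$ on the right by $u(t)$. Since $\mathsf p$ generates a maximal abelian algebra, it follows that
$$U(\pi_i)=\phi_i(\mathsf p)\,\cG$$
for a measurable unitary-valued function $\phi_i$. Next, $\chi_t*\pi_i$ is obtained from $\pi_i*\chi_t$ by the dilation $\mathsf p\mapsto t^{\a_i}\mathsf p$. This gives
\begin{equation}\label{cov}
u(t)\phi_i(s)u(t)^*=\phi_i(t^{\a_i}s),
\end{equation}
so $\phi_i$ may be taken to be strongly continuous.

By the Stone-von Neumann theorem, $\pi_i*\pi_i$ is a multiple of $\pi_i$. Its generator is $p_1\bp p_2$, where $p_1=\mathsf p\ox1$ and $p_2=\mathsf k^{d_i}\ox\mathsf p$. Now \eqref{mult} and \eqref{cov} give $\phi_i(p_1\bp p_2)=\phi_i(p_1)\phi_i(p_2)$. By Lemma \ref{expo}(2), $\phi_i(s)=g_i(se_i)$ for a positive operator $e_i$, and $S=(K,e)$ is a system by \eqref{cov}.

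Finally, expand $U(F_\bj)$ by \eqref{mult} and move the Gaussians to the right by \eqref{gauss}. Transporting the result from $F_\bj$ to $F$ gives $U=V(e;a^\bj)\cG$ for every $\bj$.
\end{proof}

\section{Gauss-Lusztig decomposition of representations}\label{sec:main}

We can now state our main result. Together with Propositions \ref{unique} and \ref{gen}, it gives Theorem \ref{intro1}.

\begin{Thm}\label{main}
For a system $S=(K,e)$, the following are equivalent.
\begin{itemize}
\item[(1)] $U_S$ is a unitary representation of $B_q^+$.
\item[(2)] $S$ is consistent.
\item[(3)] $S$ is Lusztig.
\item[(4)] For all $i\neq j$, the pair $(e_i,e_j)$ is Lusztig for the root system generated by $\a_i$ and $\a_j$.
\end{itemize}
\end{Thm}

Condition (4) is an integrated form of the quantum Serre relations. The substance of the theorem is the implication (2)$\Rightarrow$(3), for which we need three lemmas.

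For each $i$, fix a reduced word $\bj$ of $w_0$ that ends in $i$, and define the \emph{momentum}
$$P_i=[K^F_i\,(a^\bj_m)^{-1}].$$
It has weight $-\a_i$. The same formula defines the momenta of any regular system.

\begin{Lem}\label{absorb}
If $S=(K,e)$ is consistent, then
\begin{equation}\label{abs}
V(e;a)^*(1\ox P_i)V(e;a)=e_i\ox K^F_i\bp1\ox P_i.
\end{equation}
Consequently $U_S^*(1\ox P_i)U_S=e_i\ox1\bp K_i\ox P_i$.
\end{Lem}
\begin{proof}
Write $V(e;a)$ in the coordinates $a^\bj$. The operator $P_i$ commutes with $a^\bj_k$ for $k<m$, and $\<a^\bj_m,P_i\>=d_i$. So \eqref{abs} follows from \eqref{G2}. The second formula follows from \eqref{gauss}.
\end{proof}

\begin{Lem}\label{twist}
After amplification, the families $(P_i)$ and $(E_i)$ are unitarily equivalent.
\end{Lem}
\begin{proof}
Take a second copy of $F$, with generators $E'_i$ and coordinates $c$. It is consistent by Lemma \ref{rect}. For $t>0$ put $R_t=V(E';ta)$, and consider the regular system with torus and coordinates
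$$(K(t),a(t))=R_t^*\,(K^F,ta)\,R_t.$$
By \eqref{abs}, its momenta are
\begin{equation}\label{momlim}
P_i(t)=E'_i\ox K^F_i\bp t^{-1}(1\ox P_i)\ \longrightarrow\ E'_i\ox K^F_i\qquad(t\to\infty).
\end{equation}
We will show that the systems themselves converge after a rescaling.

Conjugation by $R_t^*$ is a sequence of mutations of the regular family $(c,K^F,ta)$. They are taken at the monomials $[a_kc_l]$ with $i_k=i_l$, in decreasing lexicographic order of $(k,l)$. To find the classical counterpart, take positive numbers $a_k,c_l$ and put
$$X_t=x_{i_1}(ta_1)\cdots x_{i_m}(ta_m),\qquad Y=y_{i_m}(c_m)\cdots y_{i_1}(c_1).$$
In the product $X_tY$, move the factors $x$ to the right of the factors $y$, beginning with the last factor $x$. Factors with different letters commute, and
$$x_i(a)y_i(c)=h\,y_i(c)x_i(a)\,h,\qquad h=\a_i^\vee\big(\sqrt{1+ac}\,\big).$$
At each such step, push the two copies of $h$ to the two ends of the product. This multiplies a parameter with letter $j$ by $(1+ac)^{\mp(\a_j,\a_i)/d_i}$. The sign is negative if that parameter precedes $a$, respectively $c$, in its own family, and positive if it follows. This is exactly \eqref{class}. We end with
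$$X_tY=h_t\,Y'_tX'_t\,h_t,\qquad h_t\in T,$$
and the parameters of $X'_t$ are the classical counterparts of the $a_k(t)$.

Let $B^-$ be the lower Borel subgroup and $U^\pm_{>0}$ the totally positive parts of the unipotent subgroups. By \cite[Theorem 8.7]{Lu1}, $B^-U^+_{>0}=B^-\dot w_0U^-_{>0}$. Since $X_t$ is the conjugate of $X_1$ by $\rho^\vee(t)$, we have $B^-X_t\to B^-\dot w_0$ in $B^-\backslash G$. Hence
$$B^-h_t^{-1}X'_th_t=B^-X_tY\ \longrightarrow\ B^-\dot w_0Y\in B^-U^+_{>0}.$$
So $h_t^{-1}X'_th_t$ converges in $U^+_{>0}$. It follows that the growth exponent of the $k$-th parameter of $X'_t$ depends only on the letter $i_k$.

By Lemma \ref{trop}, we can therefore rescale each $K_i(t)$ by a power of $t$, and each $a_k(t)$ by a power of $t$ depending only on $i_k$, so that the system converges to a regular system $\check F$. By Lemma \ref{moves}, changes of coordinates commute with such rescalings and are continuous. So for some real $\gamma_i$, the operators $t^{\gamma_i}P_i(t)$ converge to the momenta $\check P_i$ of $\check F$. Both this limit and the limit in \eqref{momlim} are strictly positive, which forces $\gamma_i=0$. Thus
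$$\check P_i=E_i'\ox K^F_i=\cG(E'_i\ox1)\cG^*.$$
Since $\check F$ is regular, $(\check P_i)$ is equivalent to $(P_i)$ after amplification.
\end{proof}

\begin{Lem}\label{descent}
Let $S=(K,e)$ be any system. If $S*\pi_i$ is Lusztig, then $S$ is Lusztig.
\end{Lem}
\begin{proof}
Write $g=g_i$. For a strictly positive operator $p$, let $e[p]$ be the family with
$$e[p]_i=e_i\ox1\bp K_i\ox p,\qquad e[p]_j=e_j\ox1\quad(j\neq i).$$
By hypothesis $e[\mathsf p]$ is Lusztig. Its type projections and coordinates are affiliated with $B(H)\vox W^*(\mathsf p)$. So they are given by measurable functions $\Pi_w(\cdot)$ and $c_k(\cdot)$ on $\R_{>0}$. The same functions describe $e[p]$ whenever $p$ is equivalent to a multiple of $\mathsf p$. This applies to $p_1$, $p_2$ and $p_1\bp p_2$, for a Weyl pair with $\<p_1,p_2\>=d_i$.

Put $z=K_i\ox p_2$. Then $\<e[p_1]_j,z\>=(\a_j,\a_i)$ for all $j$, so $z^{it}$ preserves the types of $e[p_1]$ and rescales its coordinates. Hence, on the range of $\Pi_w(p_1)$,
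$$(c_1(p_1),\dots,c_n(p_1),z)$$
is a Feigin family with sums $e[p_1\bp p_2]$, of type $w\star s_i$. So only types with $ws_i<w$ occur in $e[p_1\bp p_2]$, and therefore in $e[p_1]$.

For each such $w$, choose a reduced word $(j_1,\dots,j_n)$ with $j_n=i$. Then $(c_1(p_1),\dots,c_{n-1}(p_1),c_n(p_1)\bp z)$ are coordinates of $e[p_1\bp p_2]$. By Proposition \ref{unique},
$$\Pi_w(p_1\bp p_2)=\Pi_w(p_1),\qquad c_k(p_1\bp p_2)=c_k(p_1)\quad(k<n).$$
By Lemma \ref{expo}(1), $\Pi_w$ and $c_1,\dots,c_{n-1}$ are constant. That is, they are operators on $H$.

The projection $\Pi_w$ commutes with $e_j$ for $j\neq i$. It commutes with $K$, because the torus of $S*\pi_i$ preserves types. It then commutes with $e_i$ by \eqref{G1}. Restrict to $\Pi_wH$. There the operators $e_j$ with $j\neq i$ are sums of $(c_1,\dots,c_{n-1})$; let $e_i'$ be the remaining sum of this family. For almost every $r>0$ and all $s>0$, \eqref{G1} gives
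$$g(se_i)\,g(srK_i)=g(se'_i)\,g(sc_n(r)).$$
Let $r\to0$. By Lemma \ref{limit}(2), $c_n(r)$ converges to a positive operator $c_n$, and $g(se_i)=g(se_i')g(sc_n)$. The relations $\<c_k,c_n(r)\>=(\a_{j_k},\a_i)$ pass to the limit. Hence $e_i=e_i'\bp c_n$.

The kernel of $c_n$ reduces all the $c_k$. On this kernel $e$ has type $ws_i$, and on its orthogonal complement $e$ has type $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1)$\Rightarrow$(2) is Proposition \ref{gen}, since $U_S$ determines $S$.

(2)$\Rightarrow$(3). By Lemma \ref{absorb}, the family $e_i\ox1\bp K_i\ox P_i$ is equivalent to $1\ox P_i$. By Lemma \ref{twist} we may replace $P$ by $E$ on both sides, after amplification. So
$$S*F=S*\pi_{i_1}*\cdots*\pi_{i_m}$$
has type $w_0$. Applying Lemma \ref{descent} $m$ times shows that $S$ is Lusztig.

(3)$\Rightarrow$(1). The unitary $(\id\ox\Delta)V(e;a)$ is $V(e;\cdot)$ evaluated on the coordinates of $F*F$. By Lemma \ref{rect} we may evaluate it instead on the concatenated family, which has the same sums. By \eqref{gauss}, the result is $V(e;a)_{12}\,\cG_{12}V(e;a)_{13}\,\cG_{12}^*$. Since $(\id\ox\Delta)\cG=\cG_{12}\cG_{13}$, the claim follows.

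(3)$\Rightarrow$(4). Delete the variables with letters other than $i$ and $j$, and apply Lemma \ref{moves}.

(4)$\Rightarrow$(2). A braid move changes one block of coordinates with letters $i,j$, and preserves the sums of that block. By Lemma \ref{rect} in rank two, the corresponding block of factors in $V(e;a)$ does not change.
\end{proof}

\section{$G_q^+$ in the $C^*$-algebraic setting}\label{sec:cstar}

By Lemma \ref{moves} and Proposition \ref{unique}, the reduced words of $w_0$ are \emph{fully exchangeable} and \emph{integrable} in the sense of \cite{DJM}. This means that their quantum tori can be identified in a way that preserves the $E_i$, and that the $E_i$ generate these tori. By \cite[Sections 4 and 5]{DJM}, these two properties imply that $(M,\Delta)$ is a locally compact quantum group.

Let $A=C^*(B_q^+)$ be its universal group $C^*$-algebra \cite{Ku}. It is spanned by the slices of the universal representation. By Theorem \ref{main}, its nondegenerate representations are the Lusztig systems. We show below that $A$ is also the function algebra $C_0(B_q^+)$.

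The unitaries $K_\l^{is}$ form a strictly continuous representation of $\fh$ in the multiplier algebra of $A$. The translations $S\mapsto S*\chi_t$ define an action $\tau$ of $T$ on $A$, which fixes $e$ and multiplies $K_\l$ by $t^\l$. By Landstad's theorem \cite{La},
$$A=A_N\rtimes\fh,$$
with $\tau$ the dual action. Here $A_N$ plays the role of the functions on the unipotent subgroup.

If $\pi$ is the representation of $A$ given by $(K,e)$, then $\pi(A_N)''=W^*(e)$. Indeed, in the representation $\int^\oplus\pi\circ\tau_t\,dt$, both algebras are the fixed points of the dual action.

\begin{Def}\label{defG}
We put $C_0(G_q^+)=(A_N\ox_{\max}A_N)\rtimes\fh$, with the diagonal action of $\fh$.
\end{Def}

A representation of $C_0(G_q^+)$ is thus a triple $(f,K,e)$, where $(K,f)$ and $(K,e)$ are Lusztig systems and $f$ commutes with $e$. This is the Gauss decomposition of \cite{Ip1}: the two Borel subgroups share their torus, and the lower and upper unipotent variables commute. Compared with the Drinfeld double of $B_q^+$, the second copy of the torus has been removed, as in \cite[Section 8]{DSSV}.

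Let $\Sigma_{u,v}$ be the set of classes of irreducible representations in which $f$ has type $u^{-1}$ and $e$ has type $v$. The algebra $A$ is the quotient of $C_0(G_q^+)$ given by $f=0$, and we write $\Sigma_v=\Sigma_{1,v}$.

\begin{Lem}\label{center}
Let $c$ and $a$ be coordinates of $f$ and $e$, of types $u^{-1}$ and $v$. The exponents of the central monomials in the Weyl family $(c,K,a)$ form a space isomorphic to $\ker(u-v)\subset\fh$.
\end{Lem}
\begin{proof}
Consider $[c^{r'}K_\l a^r]$, where $a$ belongs to the word $(i_1,\dots,i_m)$. Put
$$\sigma=\sum_kr_k\a_{i_k},\qquad\mu_l=\l+\sigma-2\sum_{k\leq l}r_k\a_{i_k}.$$
The monomial commutes with $K$ if and only if $c^{r'}$ has weight $-\sigma$. It commutes with $a_l$ if and only if $r_ld_{i_l}=(\mu_{l-1},\a_{i_l})$, that is, $\mu_l=s_{i_l}\mu_{l-1}$. These conditions determine $r$ from $\l+\sigma$, and they give $\l+\sigma=v(\l-\sigma)$. In the same way, commutation with $c$ determines $r'$ from $\l-\sigma$, and gives $\l+\sigma=u(\l-\sigma)$. So the required isomorphism sends the monomial to $\l-\sigma$.
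\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
\emph{Classification.} By Proposition \ref{unique}, a representation of $C_0(G_q^+)$ is a direct sum over pairs $(u,v)$. On each summand it generates the same von Neumann algebra as the Weyl family $(c,K,a)$. Conversely, every Weyl family with these brackets defines a representation, by Theorem \ref{main}. The Stone-von Neumann theorem now shows that $C_0(G_q^+)$ is of type I. It also shows that $\Sigma_{u,v}$ is parametrized by the values of the central monomials, that is, by $\ker(u-v)^*$.

In the coordinates \eqref{cell}, the standard Poisson bracket of $G$ is log-canonical, with coefficients proportional to the brackets of this Weyl family (see \cite{KZ}). So the symplectic leaves of $G_{>0}^{u,v}$ are the level sets of the same monomials. This gives the bijection.

\emph{Topology of $\Sigma_{u,v}$.} The group $T\times T$ acts on $C_0(G_q^+)$ by $K_\l\mapsto t^\l K_\l$ and $e_i\mapsto t'^{\a_i}e_i$, fixing $f$. It multiplies the central monomial of Lemma \ref{center} by $t^\l t'^\sigma$. So its orbits on the spectrum are the sets $\Sigma_{u,v}$. There are finitely many of them, so the orbit space is countably separated. By Glimm's theorem \cite{Gl}, each orbit is locally closed and homeomorphic to the corresponding homogeneous space, which is $\ker(u-v)^*$. This proves (1).

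\emph{Closures.} Let $u'\leq u$ and $v'\leq v$. Choose reduced subwords for $u'^{-1}$ and $v'$, and multiply all the other coordinates by $\epsilon$. As $\epsilon\to0$, the unitaries $U_{(K,f)}$ and $U_{(K,e)}$ converge strongly to those of a representation of type $(u',v')$. Products of their slices span $C_0(G_q^+)$, so this representation is weakly contained in $\Sigma_{u,v}$. The closure of $\Sigma_{u,v}$ is invariant under $T\times T$, hence it contains all of $\Sigma_{u',v'}$. In particular $\Sigma_{w_0}$ is dense in the spectrum of $A$, and being locally closed, it is open.

For the converse we first treat $A$. Let $S\in\Sigma_{v'}$ lie in the closure of $\Sigma_v$, and let $S'$ be a system of type $y=v'^{-1}w_0$. By Lemma \ref{rect}, the product $*$ corresponds to the tensor product of unitary representations, so it preserves weak containment. Thus $S*S'$, which has type $w_0$, is weakly contained in representations of type $v\star y$. Since $\Sigma_{w_0}$ is open, $v\star y=w_0$. But $v\star y=v''y$ for some $v''\leq v$, and so $v'=v''\leq v$.

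For $C_0(G_q^+)$, restrict to each of the two copies of $A$. Restriction preserves weak containment, so (2) follows.

\emph{Composition series.} By (2), a linear ordering of $W\times W$ that refines the product Bruhat order gives a chain of ideals, whose subquotients $J_{u,v}$ have spectra $\Sigma_{u,v}$. Choose $\pi\in\Sigma_{u,v}$ and a vector subgroup $L\subset T\times T$ that acts simply transitively on $\Sigma_{u,v}$. The algebra $J_{u,v}$ is of type I with Hausdorff spectrum. Hence the map $x\mapsto(l\mapsto\pi(l\cdot x))$ sends it isometrically into $C_0(L,\cK)$. This map is onto by the Stone-Weierstrass theorem for continuous fields \cite[10.5]{Di}. This proves (3).
\end{proof}

It remains to identify $A$ with the function algebra of the Borel subgroup.

\begin{Prop}\label{selfdual}
The regular representation of $B_q^+$ is equivalent to $U_F$ after amplification, and
$$C^*(B_q^+)=C_r^*(B_q^+)\cong C_0(B_q^+).$$
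\end{Prop}
\begin{proof}
By Theorem \ref{main}, the regular representation is $U_\Lambda$ for a Lusztig system $\Lambda$. By the pentagon equation (Fell absorption), $F*\Lambda$ is a multiple of $\Lambda$. By Lemma \ref{reg}, $F*\Lambda$ is regular. This proves the first claim.

The support of $F$ in the spectrum of $A$ is closed and $T$-invariant, and it meets the dense orbit $\Sigma_{w_0}$. So $F$ is a faithful representation of $A$, and $A=C_r^*(B_q^+)$.

Finally, $C_r^*(B_q^+)$ and $C_0(B_q^+)$ are the closed spans of the slices of $U_F\in M\vox M$ over its two legs. By Lemma \ref{rect}, $U_F$ is invariant under the flip, so the two spans coincide.
\end{proof}

\begin{Ex}
Let $G=SL_N$. An irreducible representation in $\Sigma_{u,v}$ acts on $L^2(\R^n)$, where
$$2n=\ell(u)+\ell(v)+N-1-\dim\ker(u-v).$$
For the open cell of the Borel subgroup this gives $n=\lfloor N^2/4\rfloor$, the number of $q$-tori found in \cite[Section 6]{Ip1}. For $N=2$, the spectrum of $C_0(G_q^+)$ consists of a line of characters, two further points, and an open dense line.
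\end{Ex}

\begin{Rem}
The last section of \cite{Ip1} proposes a $C^*$-algebra spanned by integrals of imaginary powers of the Gauss-Lusztig variables, and asks whether it satisfies the density conditions for $\Delta$. In our normalization that construction gives the ideal $J$ of the open cell, since both algebras are identified with $C_0(L,\cK)$ by the same representations. The density conditions fail for $J$, already for the Borel subgroup. Indeed, the counit $\varepsilon$ vanishes on $J$, while $(\varepsilon\ox\id)(\Delta(x)(1\ox y))=xy$. So $\Delta(J)(1\ox J)\not\subset J\ox J$, and boundary cells have to be included.
\end{Rem}

We have determined the topology of each $\Sigma_{u,v}$ and the closure relations among these sets, but not the closure of a single point. Lemma \ref{trop} suggests that this too is governed by the classical picture.

\begin{Con}
The bijection of Theorem \ref{intro2} is a homeomorphism from the spectrum of $C_0(G_q^+)$ onto the space of symplectic leaves of $G_{\geq0}$, with its quotient topology.
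\end{Con}

\end{document}
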